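# Glauber dynamics and the equilibrium TAP states of the Sherrington–Kirkpatrick model: ultrametric memory and the absence of power-law relaxation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Glauber dynamics for the Sherrington–Kirkpatrick model from a uniform start, with $N\to\infty$ before $t\to\infty$. No temperature schedule makes the energy converge to the ground-state energy at a polynomial rate. At no temperature below the critical one do the local magnetizations approach the equilibrium TAP states at a polynomial rate. If the dynamics equilibrates at all, then it forgets every finite time, its states are asymptotically ultrametric, and along a sequence of times its response is given by the Parisi measure. The lower bounds follow because this structure requires the dynamics to have visited more states than time allows.

## 1 Introduction

Let $G$ be a symmetric $N\times N$ matrix with zero diagonal and independent $\mathcal N(0,1/N)$ entries above it, and let $H_N(x)=\frac12x\cdot Gx$. A *schedule* is a measurable, locally bounded function $\beta(\cdot):[0,\infty)\to[0,\infty)$.

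Glauber dynamics starts from a uniform $\sigma_0\in\{-1,1\}^N$. When the clock of site $i$ rings at time $t$, its spin is resampled with mean $\tanh(\beta(t)(G\sigma_t)_i)$. The clocks are independent. Either all are Poisson processes of rate one, or all have the form $\phi_i+\{0,1,2,\dots\}$ with $\phi_i$ uniform on $[0,1]$, which gives sweeps in a fixed random order. Put

$$e(t)=\lim_{N\to\infty}N^{-1}\mathbb E H_N(\sigma_t),\qquad e_*=\lim_{N\to\infty}N^{-1}\mathbb E\max_\sigma H_N(\sigma).$$

The first limit exists by Proposition 2.2.

The equilibrium states of this model are described by the generalized TAP free energy of Chen, Panchenko and Subag [CPS], whose near-maximizers have been characterized by Pei [Pei26, Corollary 6]. We ask whether the physical dynamics reaches them. Cugliandolo and Kurchan [CK94] predicted that it attains the equilibrium energy, and simulations have long been fitted by power laws [MPR98]. We show that convergence to these states and power-law relaxation are incompatible.

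**Theorem 1 (No schedule converges at a polynomial rate).** *For every schedule and every $a>0$,*

$$\limsup_{t\to\infty}\ t^{a}\,\bigl(e_*-e(t)\bigr)=\infty .$$

The schedule need not be monotone or bounded. The theorem cannot come from an overlap gap: the Parisi measure is supported on an interval [Lop26], so Montanari's message-passing algorithm [Mon19] reaches $e_*-\varepsilon$ for every $\varepsilon>0$. Logarithmically slow annealing was suggested on numerical and heuristic grounds in [GSL86, HF86]. To our knowledge, no superpolynomial lower bound was known for this model on these time scales.

Theorem 1 has two limitations. It does not decide whether $e(t)\to e_*$ for some schedule. It also concerns one schedule followed forever, and does not cover a family of schedules each tuned to its own horizon.

### 1.1 Setting and relaxation at a fixed temperature

**The Parisi functional.** Fix $\beta\in(1,\infty]$. For a nonnegative, nondecreasing, integrable $\gamma$ on $[0,1)$, let $\Phi_\gamma$ solve

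$$\partial_w\Phi+\tfrac12\bigl(\Phi_{yy}+\gamma(w)\Phi_y^2\bigr)=0,\qquad \Phi(1,y)=\beta^{-1}\log\cosh\beta y,\tag{1.1}$$

where the terminal value is $|y|$ if $\beta=\infty$. Put

$$\mathcal P(\gamma)=\Phi_\gamma(0,0)-\frac12\int_0^1w\gamma(w)\,dw .$$

For $\beta<\infty$ we take $\gamma(w)=\beta\zeta([0,w])$, with $\zeta$ a probability measure on $[0,1]$. The minimum of $\mathcal P$ is then the free energy $f_{\rm eq}$ [Tal06], and $q\in(0,1)$ denotes the top of the support of the Parisi measure. For $\beta=\infty$ the minimum is $e_*$ [AC17], and we set $q=1$.

**The TAP free energy.** For $m\in[-1,1]^N$ let $q_m=|m|^2/N$. Let $\Phi^*_\gamma(w,x)=\inf_y\{\Phi_\gamma(w,y)-xy\}$, and define

$$F_\gamma(m)=H_N(m)+\sum_i\Phi_\gamma^*(q_m,m_i)-\frac N2\int_{q_m}^1w\gamma(w)\,dw,\qquad F_{\rm TAP}=\inf_\gamma F_\gamma .$$

These are the functions of [Pei26] divided by $\beta$. For $\beta<\infty$, the maximum of $F_{\rm TAP}/N$ tends to $f_{\rm eq}$ [CPS]. From now on $\gamma$ is the minimizer of $\mathcal P$, and $\Phi=\Phi_\gamma$.

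**The state occupied by the dynamics.** The local magnetization at time $t$ and resolution $\ell$ averages out the thermal noise of the last $\ell$ units of time:

$$m(t,\ell)=\mathbb E\bigl[\sigma_t\mid G,\ \text{clocks},\ \sigma_{t-\ell}\bigr].$$

For $\beta<\infty$ and $m=m(t,\ell)$ define

$$\Delta(t,\ell)=\limsup_{N\to\infty}\mathbb E\Bigl[f_{\rm eq}-\frac{F_{\rm TAP}(m)}N+|q_m-q|+\Bigl|\frac{\sigma_{t-\ell}\cdot m}N-q\Bigr|\Bigr].$$

Thus $\Delta$ is small when $m$ is a near-maximizer at the Edwards–Anderson radius and the configuration lies in its band. Power-law equilibration would give a bound such as $\Delta(t,\ell)\le K(\ell^{-a}+(\ell/t)^a)$. The next theorem excludes this and much weaker bounds.

**Theorem 2 (No power-law relaxation to equilibrium).** *Let $\beta\in(1,\infty)$, and let the schedule be bounded, for instance constant and equal to $\beta$. There are no $K<\infty$ and $a\in(0,1)$ such that*

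$$\Delta(t,\ell)\le K\ell^{-a}\qquad\text{whenever } 1\le\ell\le t^a .$$

So after a quench, either the dynamics does not converge to equilibrium TAP states, or the convergence is slower than every power law.

### 1.2 The memory of an equilibrating dynamics

The dynamics *equilibrates at $\beta=\infty$* if $e(t)\to e_*$. In that case set $\ell(t)=0$.

It *equilibrates at $\beta<\infty$* if the schedule is bounded and $\lim_{\ell\to\infty}\limsup_{t\to\infty}\Delta(t,\ell)=0$. In that case fix a measurable $\ell(t)\le t$ such that $\ell(t)\to\infty$, $t-\ell(t)\to\infty$ and $\Delta(t,\ell(t))\to0$.

In both cases put $m(t)=m(t,\ell(t))$. Let $C(t,s)$ and $p(t,s)$ be the limits in probability of $\sigma_t\cdot\sigma_s/N$ and $m(t)\cdot m(s)/N$. Let $R(t,s)$ be the limiting linear response of a spin at time $t$ to a field acting on it at time $s$.

**Theorem 3 (Equilibration forces ultrametric memory).** *Suppose that the dynamics equilibrates at $\beta\in(1,\infty]$.*

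*(a) (Loss of memory.) For every $s$, $C(t,s)\to0$ as $t\to\infty$.*

*(b) (Ultrametricity.) As $t_1,t_2,t_3\to\infty$,*

$$p(t_1,t_3)\ge\min\{p(t_1,t_2),p(t_2,t_3)\}-o(1).$$

*(c) (Response.) We have $\gamma>0$ on $(0,q)$. There are $t_n\to\infty$ such that, for every continuous $f$ with compact support in $(0,q)$,*

$$\int_0^{t_n}f\bigl(p(t_n,s)\bigr)R(t_n,s)\,ds\longrightarrow\int_0^qf(w)\gamma(w)\,dw .$$

Parts (a) and (b) are the weak ergodicity breaking and the dynamical ultrametricity of [CK94]. Part (c) is the relation between the fluctuation–dissipation ratio and the Parisi measure proposed in [CK94, FMPP98]. The simulations of [BBMPR20] suggest that $C(t,s)$ has a positive limit in mean-field spin glasses. By (a), that behaviour rules out equilibration here.

### 1.3 How the proofs work

**A martingale for every state.** As $N\to\infty$, a spin evolves in a Gaussian field plus a retarded self-interaction, which is ferromagnetic. Cloning the dynamics at a variable time gives a filtration of this effective process (Section 2). Every state becomes a martingale, and the overlap of two such martingales is nondecreasing.

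**Two near-optimal states branch once.** The martingale of a near-optimal state is nearly the Auffinger–Chen martingale, which is marginally stable at every level. Two of them can gain overlap only while their susceptibilities coincide. After they separate, the remaining gain is bounded by a power of the error (Proposition 3.2). This gives ultrametricity.

**Counting.** Gaussian integration by parts expresses the field at a state through earlier states, weighted by $R$. Every level of overlap must carry positive weight, while a single cluster of earlier states carries polynomially small weight. So each state has polynomially many distinct predecessors at each level. These are near-optimal too. Repeating the argument at increasing levels produces more than $t$ distinct states before time $t$.

The errors in this argument are multiplied by the total response $\int_0^tR(t,s)\,ds$, for which we have no uniform bound. Lemma 4.2 selects times at which it is bounded and whose predecessors mostly have the same property.

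### 1.4 Earlier work and organization

**TAP states.** The generalized TAP free energy is from [CPS], and its upper deviations are studied in [Bou26, Pei26]. Pei proves that every near-maximizer has the Auffinger–Chen field law. Lemma 3.1 is a pathwise counterpart for states produced by the dynamics.

**Dynamics.** Mean-field limits go back to Ben Arous and Guionnet [BG97] for Langevin dynamics and to Grunwald [Gru96] for Glauber dynamics. Dandi, Gamarnik, Pernice and Zdeborová [DGPZ25] treat block sweeps. Sellke [Sel25] proves exponentially slow mixing from the worst initial condition at low temperature. Huang and Sellke [HS25] prove that several classes of algorithms miss stable local optima. These results give no rate for the energy reached from a random start.

**Existing arguments that we adapt.**

- The verification inequality (3.1) is the duality used by El Alaoui, Montanari and Sellke [AMS21].
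- Attaching a martingale to an algorithm through correlated runs follows Huang and Sellke [HS21].
- The comparison of two susceptibilities resembles the argument for temperature chaos in [Pan16].
- Appendix A proves the mean-field limit by a change of measure, in the spirit of [BG97, Gru96], because we need it for cloned trajectories.

**Organization.** Section 2 describes the effective process, and Section 3 treats near-optimal states. Section 4 proves Theorem 3, and Section 5 proves Theorems 1 and 2. Section 6 lists open problems. The appendices contain the mean-field limit and the facts on the Parisi equation.

## 2 The effective spin and its filtration

The *marks* of a single spin are a clock, a uniform initial value $S_0\in\{-1,1\}$, and independent uniform variables on $[0,1]$ attached to the rings. Let $\eta$ be a centered Gaussian process independent of the marks, and let $R$ be a kernel. The field is

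$$h(t)=\eta(t)+\int_0^tR(t,s)S_s\,ds .$$

At a ring $t$ the spin $S$ is set to $+1$ if its uniform variable is at most $\frac12(1+\tanh\beta(t)h(t))$, and to $-1$ otherwise. Put

$$\Lambda(t)=\sum_{\text{rings }s\le t}\beta(s)\bigl(S_s-\tanh\beta(s)h(s)\bigr).$$

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of random variables in $L^2$. We write $\|\cdot\|_2$ for the norm of $L^2(ds)$. The next two propositions are proved in Appendix A.

**Proposition 2.1 (The effective spin).** *There are a locally bounded kernel $R\ge0$, a process $\eta$ and a filtration $(\mathcal C_b)_{b\ge-1}$ with the following properties. Let $P_b=\mathbb E[\,\cdot\mid\mathcal C_b]$, and let $V$ be the closed span of the variables $P_bS_t$.*

*(a) $S_t$ and $\Lambda(t)$ are $\mathcal C_t$-measurable. The function $b\mapsto\langle P_bS_t,S_s\rangle$ is continuous and nondecreasing, and it vanishes at $b=-1$.*

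*(b) There is a linear isometry $T$ from $V$ onto a centered Gaussian space independent of the marks, with $TS_t=\eta(t)$ and $TP_b=P_bT$. The space $T(1-P_b)V$ is independent of $\mathcal C_b$.*

*(c) For $z\in V$,*

$$\mathbb E[S_t\,Tz]=\int_0^tR(t,s)\langle z,S_s\rangle\,ds .\tag{2.1}$$

*(d) The process $\Lambda$ is a martingale conditionally on $TV$. For deterministic $f$,*

$$\mathbb E\Bigl[S_t\int_0^\infty f\,d\Lambda\Bigr]=\int_0^tR(t,s)f(s)\,ds,\qquad\Bigl\|\int_0^\infty f\,d\Lambda\Bigr\|\le\|\beta(\cdot)f\|_2 .\tag{2.2}$$

**Proposition 2.2 (Mean-field limit).** *Let $m=m(t,\ell)$ and $x=P_{t-\ell}S_t$, and define $m',x'$ in the same way from $(t',\ell')$. As $N\to\infty$:*

- *$m\cdot m'/N\to\langle x,x'\rangle$ in probability;*
- *$m_1\to x$ in law;*
- *$\mathbb EH_N(m)/N\to\mathbb E[x\,Tx]$.*

*The derivative of $\mathbb E\sigma_{t,1}$ with respect to a field applied at site $1$ during $[0,s]$, at zero field, converges to $\int_0^sR(t,s')\,ds'$ for $s\le t$.*

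A *state* is a variable of the form $x=P_bS_t$. By Proposition 2.1(a), the function $b\mapsto\langle P_bx,y\rangle$ is nondecreasing for any two states $x,y$. Also, if $y$ is a state and $z=(P_{b''}-P_{b'})y$ with $b'\le b''$, then

$$0\le\langle z,P_bS_s\rangle\le\langle z,S_s\rangle\qquad\text{for all }b,s .\tag{2.3}$$

Let $x$ be a state and $q_x=\|x\|^2$. For $0\le w\le q_x$, its *ancestor* $x_w$ is $P_bx$, where $b$ is the first parameter with $\|P_bx\|^2=w$. Then $(x_w)$ is a martingale with $\|x_w\|^2=w$. By Proposition 2.1(b), $B_w=Tx_w$ is a standard Brownian motion in the same filtration.

## 3 Near-optimal states branch once

Define the value and the gap of a state by

$$\mathcal F(x)=\mathbb E[x\,Tx]+\mathbb E\,\Phi^*(q_x,x)-\frac12\int_{q_x}^1w\gamma(w)\,dw,\qquad g(x)=\mathcal P(\gamma)-\mathcal F(x)+|q_x-q| .$$

Introduce the processes

$$X_w=B_w+\int_0^w\gamma(v)x_v\,dv,\qquad Z_w=\Phi_y(w,X_w),\qquad U_w=\Phi_{yy}(w,X_w).$$

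Itô's formula and (1.1) give

$$\mathbb E\,\Phi(q_x,X_{q_x})=\Phi(0,0)+\frac12\int_0^{q_x}\gamma(w)\bigl(w-\|x_w-Z_w\|^2\bigr)dw .$$

By the definition of $\Phi^*$, we have $\Phi(q_x,X_{q_x})\ge xX_{q_x}+\Phi^*(q_x,x)$. Moreover $\mathbb E[xX_{q_x}]=\mathbb E[x\,Tx]+\int_0^{q_x}w\gamma(w)\,dw$. Therefore

$$\frac12\int_0^{q_x}\gamma(w)\,\|x_w-Z_w\|^2\,dw\le\mathcal P(\gamma)-\mathcal F(x).\tag{3.1}$$

In particular $g\ge0$. Proposition 2.2 and $F_{\rm TAP}\le F_\gamma$ give

$$g(S_t)=e_*-e(t)\quad(\beta=\infty),\qquad g(P_{t-\ell}S_t)+|C(t,t-\ell)-q|\le\Delta(t,\ell)\quad(\beta<\infty).\tag{3.2}$$

An *$\varepsilon$-state* is a state with $g\le\varepsilon$. We assume from now on that $\varepsilon$-states exist for every $\varepsilon>0$, since otherwise (3.2) leaves nothing to prove. In this section $o(1)$ refers to $\varepsilon\to0$ and is uniform over $\varepsilon$-states.

Let $X^*$ be the Auffinger–Chen process driven by $B$:

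$$dX^*_w=\gamma(w)\Phi_y(w,X^*_w)\,dw+dB_w,\qquad X^*_0=0 .$$

Put $M_w=\Phi_y(w,X_w^*)$, $U_w^*=\Phi_{yy}(w,X^*_w)$ and $\chi(w)=\mathbb EU^*_w$. The laws of these processes do not depend on the state. Call $\bar q$ *admissible* if $\beta<\infty$ and $\bar q\le q$, or if $\beta=\infty$ and $\bar q<1$.

**Lemma 3.1 (Rigidity).** *Let $x$ be an $\varepsilon$-state, and let $\bar q$ be admissible.*

*(a) For each $w<q$, $\|x_w-M_w\|=o(1)$.*

*(b) On $(0,q)$ we have $\gamma>0$, $\chi\le1$ and $\chi'=-\gamma$. If $\beta=\infty$, then $\chi(1-)=0$.*

*(c) Uniformly in $w\le\bar q\wedge q_x$, $\mathbb EU_w=\chi(w)+o(1)$ and $\mathbb EU_w^2=1+o(1)$.*

*(d) For small $\varepsilon$ there is $\hat w<q$, with $\hat w=q-o(1)$, such that*

$$\Bigl\|x-\int_0^{\hat w}U_w\,dB_w\Bigr\|\le C\varepsilon^{1/12}.\tag{3.3}$$

*Moreover, $\mathbb EU_w\le\chi(\bar q)+o(1)$ for $\bar q\le w\le\hat w$.*

*Proof.* (a) Let $n(w)=\|x_w-M_w\|$ and $I(w)=\int_0^w\gamma n$. Then $\|X_w-X^*_w\|\le I(w)$. On $[0,\bar q\wedge q_x]$, (B1) gives

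$$n(w)\le\|x_w-Z_w\|+CI(w).$$

By (3.1) and Gronwall's inequality, $I\le C\sqrt\varepsilon$ there.

The function $n$ is nondecreasing, since $x_w-M_w$ is a martingale. Given $w<q$, choose $w'\in(w,q)$ with $\int_w^{w'}\gamma>0$, using (B2). Then $n(w)\le I(w')/\int_w^{w'}\gamma=o(1)$.

(b) Letting $\varepsilon\to0$ in (a) gives $\mathbb EM_w^2=w$ on $[0,q)$. Since $dM=U^*dB$, this means $\mathbb E(U^*_w)^2=1$. Hence $\chi\le1$. The drift of $U^*$ is $-\gamma(U^*)^2$, so $\chi'=-\gamma$.

Suppose that $\gamma$ vanishes on an initial interval. There $\Phi_{yy}(w,B_w)$ is a martingale with constant second moment, so $\Phi_{yy}(w,\cdot)\equiv1$. This contradicts (B3).

If $\beta=\infty$, then $M_1=\lim_{w\uparrow1}M_w$ takes values in $\{-1,1\}$, and so $\mathbb E|M_1-M_w|=1-w$. Hölder's inequality with exponents $4/3$ and $4$ yields

$$\int_w^1\chi=\mathbb E[(M_1-M_w)(B_1-B_w)]\le C(1-w)^{5/4}.$$

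As $\chi$ is decreasing, $\chi(1-)=0$.

(c) This follows from $\|X_w-X^*_w\|\le C\sqrt\varepsilon$, from (B1), and from $\mathbb E(U_w^*)^2=1$. The last identity extends to $w=q$ by continuity if $\beta<\infty$.

(d) Let $\delta=\varepsilon^{1/6}$. By (3.1), some $\hat w\in[q_x-2\delta,q_x-\delta]$ has $\|x_{\hat w}-Z_{\hat w}\|^2\le C\varepsilon/\delta$. Also $\|x-x_{\hat w}\|^2\le2\delta$. By Itô's formula,

$$dZ=U\bigl(dB+\gamma(x_w-Z_w)\,dw\bigr),\qquad dU=\Phi_{yyy}\bigl(dB+\gamma(x_w-Z_w)\,dw\bigr)-\gamma U^2dw .$$

Inequality (3.1) gives $\int\gamma\|x_w-Z_w\|\,dw\le C\sqrt\varepsilon$. By (B4), the terms containing $x_w-Z_w$ therefore contribute at most $C\sqrt\varepsilon/\delta$ to $Z$ and $C\sqrt\varepsilon/\delta^2$ to $U$ on $[0,\hat w]$. Since $Z_0=0$, both claims follow. ∎

The exponent in the next estimate does not depend on $\kappa$ or $\bar w$. This is needed in Section 5.

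**Proposition 3.2 (No overlap is gained after branching).** *Fix $\kappa>0$ and $\bar w<q$. There is $C$ such that the following holds for small $\varepsilon$. Let $x,y$ be $\varepsilon$-states, and let $b'\le b''$ satisfy*

$$\|P_{b'}(x-y)\|^2\ge\kappa,\qquad\|P_{b''}y\|^2\le\bar w .$$

*Then $z=(P_{b''}-P_{b'})y$ satisfies*

$$0\le\langle x,z\rangle\le C\varepsilon^{1/12},\qquad|\mathbb E[x\,Tz]|\le C\varepsilon^{1/12}.$$

*Proof.* Put $u(b)=\|P_bx\|^2$, $v(b)=\|P_by\|^2$ and $r(b)=\langle P_bx,y\rangle$. The Gaussian martingales $B^x(b)=TP_bx$ and $B^y(b)=TP_by$ have brackets $u,v$ and cross-variation $r$. Let $U^x(b)$ and $U^y(b)$ be the integrands of (3.3) at the levels $u(b)$ and $v(b)$, set to zero above the respective levels $\hat w$. By (3.3) and the Itô isometry,

$$\int_{b'}^{b''}dr=\int_{b'}^{b''}\mathbb E[U^xU^y]\,dr+O(\varepsilon^{1/12}),\qquad\mathbb E[x\,Tz]=\int_{b'}^{b''}\mathbb EU^x\,dr+O(\varepsilon^{1/12}).$$

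The left side of the first identity is $\langle x,z\rangle$. We have $dr\ge0$ and $0\le\mathbb EU^x\le1+o(1)$. It therefore suffices to find $c>0$ with $\mathbb E[U^xU^y]\le1-c$ on $[b',b'']$.

If $\beta<\infty$, take $\bar q=q$. If $\beta=\infty$, take $\bar q\in(\bar w,1)$ such that

$$\chi(\bar q)\sup_{[0,\bar w]\times\mathbb R}\Phi_{yy}\le\tfrac14 .$$

Where $u$ exceeds $\bar q$ or the level $\hat w$ of $x$, Lemma 3.1(d) gives $\mathbb E[U^xU^y]\le\frac12$. Elsewhere Lemma 3.1(c) gives

$$\mathbb E[U^xU^y]=1-\tfrac12\|U^x-U^y\|^2+o(1).$$

We bound $\|U^x-U^y\|$ from below in two cases.

*Case $|u-v|\ge\kappa/2$.* Here $\|U^x-U^y\|\ge|\chi(u)-\chi(v)|-o(1)$. This is bounded below because $\chi$ is continuous and strictly decreasing.

*Case $|u-v|<\kappa/2$.* We have $r\ge0$ and $u+v-2r=\|P_b(x-y)\|^2\ge\kappa$. Hence

$$4(uv-r^2)=(u+v)^2-4r^2-(u-v)^2\ge\tfrac34\kappa^2 .$$

So the Gaussian pair $(B^x(b),B^y(b))$ is uniformly nondegenerate. For each $A$, the event $\{|B^y|\le1,\ B^x\ge A\}$ has probability bounded below.

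For either state, $|X-B|\le\int_0^1\gamma$. By (B3), on this event $U^y\ge c'$ for some $c'>0$ independent of $A$. Also $U^x\le c'/2$ there once $A$ is large. This gives the lower bound. ∎

**Corollary 3.3 (Synchronization and ultrametricity).** *For $\varepsilon$-states $x,y,y'$, uniformly in $w$,*

$$\langle x_w,y\rangle=\min\{w,\langle x,y\rangle\}+o(1),\tag{3.4}$$

$$\langle y,y'\rangle\ge\min\{\langle x,y\rangle,\langle x,y'\rangle\}-o(1).\tag{3.5}$$

*Proof.* Keep the notation $u,v,r$, put $p=\langle x,y\rangle$, and fix a small $\delta>0$. Let $b'$ be the first parameter with $\|P_{b'}(x-y)\|=\delta$, or $\infty$ if there is none.

For $b\le b'$ we have $|u-r|\le\delta$ and $r\le p$. Thus $|r-\min\{u,p\}|\le\delta$.

Suppose that $b'<\infty$, and apply Proposition 3.2 with $\kappa=\delta^2$ and $\bar w=q-\delta^2$. The part of $y$ above level $\bar w$ has norm at most $\delta+o(1)$. Hence $p-r(b')\le\delta+o(1)$. For $b\ge b'$, both $r$ and $\min\{u,p\}$ then lie in $[p-2\delta-o(1),p]$. Since $\delta$ is arbitrary, (3.4) follows.

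For (3.5), let $w=\min\{\langle x,y\rangle,\langle x,y'\rangle,q-\varepsilon\}$. By the monotonicity of $r$ and (3.4),

$$\langle x_w,y_w\rangle=\min\{\langle x_w,y\rangle,\langle x,y_w\rangle\}=w-o(1).$$

So $\|x_w-y_w\|=o(1)$, and likewise $\|x_w-y'_w\|=o(1)$. Monotonicity now gives $\langle y,y'\rangle\ge\langle y_w,y'_w\rangle=w-o(1)$. ∎

## 4 The memory of an equilibrating dynamics: Theorem 3

Assume that the dynamics equilibrates, and put $x(t)=P_{t-\ell(t)}S_t$. Then $g(x(t))\to0$ and $p(t,s)=\langle x(t),x(s)\rangle$. For a set $A$ of times write $R(t,A)=\int_{A\cap[0,t]}R(t,s)\,ds$.

### 4.1 Two bounds on the response

**Lemma 4.1 (The response is spread out).** *If $P_bS_t$ is an $\varepsilon$-state and $0\le b\le t$, then, as $\varepsilon\to0$,*

$$\Bigl|\int_0^bR(t,s)f(s)\,ds\Bigr|\le o(1)\,\|\beta(\cdot)f\|_2$$

*uniformly in $b,t,f$. In particular, $R(t,[0,s_0])\to0$ as $t\to\infty$ for every $s_0$.*

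*Proof.* Let $x=P_bS_t$. By (2.2), the integral equals $\mathbb E[x\int_0^bf\,d\Lambda]$. The variable $M_w$ is a function of $TV$, so it is orthogonal to $\int_0^bf\,d\Lambda$. By Lemma 3.1(a), $\|x-M_w\|\le\sqrt{q-w}+o(1)$. Apply the Cauchy–Schwarz inequality and (2.2), and let $w\uparrow q$. ∎

Choose a positive nonincreasing function $\omega\le1$ with $\|\beta(\cdot)\omega\|_2\le1$. Regard $R$ as an integral operator, and set

$$\psi=\sum_{k\ge0}2^{-k}R^k\omega,\qquad\varphi(t)=\inf_{s\le t}\psi(s)>0 .$$

Call a time $t$ *$L$-light* if $\psi(t)\le L\varphi(t)$.

**Lemma 4.2 (Light times).** *For some $L_0$ there are arbitrarily large $L_0$-light times. If $t$ is $L$-light, then for every $L'>0$,*

$$R(t,[0,t])\le2L,\qquad R\bigl(t,\{s:\ s\text{ is not }L'\text{-light}\}\bigr)\le2L/L' .$$

*Proof.* Define $T^*:V\to V$ by $\langle T^*y,z\rangle=\mathbb E[y\,Tz]$. This operator is a contraction, and (2.1) says that $T^*S_t=\int_0^tR(t,s)S_s\,ds$. By (2.2), for $k\ge1$,

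$$(R^k\omega)(t)=\mathbb E\Bigl[\bigl((T^*)^{k-1}S_t\bigr)\int_0^\infty\omega\,d\Lambda\Bigr]\le1 .$$

Thus $\omega\le\psi\le2$.

If $\inf\psi>0$, every time is $L_0$-light for some $L_0$. Otherwise, given $t_0$, choose $t_1$ with $\varphi(t_1)<\varphi(t_0)/2$, and then $t\le t_1$ with $\psi(t)\le2\varphi(t_1)$. This $t$ exceeds $t_0$ and is $2$-light.

Finally, $R\psi\le2\psi$. So for an $L$-light $t$,

$$\int_0^tR(t,s)\psi(s)\,ds\le2L\varphi(t).$$

Every $s\le t$ has $\psi(s)\ge\varphi(t)$. If $s$ is not $L'$-light, then $\psi(s)\ge L'\varphi(t)$. Both bounds follow. ∎

### 4.2 The response at each level

**Proposition 4.3.** *Fix $L$ and a continuous $f$ with compact support in $(0,q)$. As $t\to\infty$ through $L$-light times,*

$$\int_0^tf(p(t,s))R(t,s)\,ds\longrightarrow\int_0^qf\gamma .$$

*Proof.* The total response is at most $2L$, so we may assume that $f$ is smooth. Put $x=x(t)$ and

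$$z=-\int f''(w)\,x_w\,dw .$$

Then $Tz=\int f'\,dB$, and $Tz$ is $\mathcal C_{t-\ell(t)}$-measurable. By (2.1) and Lemma 3.1,

$$\int_0^tR(t,s)\langle z,S_s\rangle\,ds=\mathbb E[x\,Tz]=\int f'\chi+o(1)=\int f\gamma+o(1).\tag{4.1}$$

We have $-\int f''(w)\min\{w,p\}\,dw=f(p)$. So (3.4) gives $\langle z,x(s)\rangle=f(p(t,s))+o(1)$ as $s,t\to\infty$. Bounded times $s$ are negligible by Lemma 4.1. For $\beta=\infty$ we have $x(s)=S_s$, and the proof is complete.

For $\beta<\infty$ it remains to replace $S_s$ by $x(s)$ in (4.1). Fix $\ell_0$. For large $s$, by (3.2),

$$\|P_{s-\ell_0}S_s-x(s)\|^2=\|P_{s-\ell_0}S_s\|^2-\|x(s)\|^2\le\Delta(s,\ell_0)+\Delta(s,\ell(s)).\tag{4.2}$$

This is small when $\ell_0$ and then $s$ are large. Next,

$$|\langle z,S_s-P_{s-\ell_0}S_s\rangle|\le d(s):=\|(P_s-P_{s-\ell_0})z\|,\qquad\int_{\ell_0}^\infty d(s)^2\,ds\le\ell_0\|z\|^2 .$$

The function $d$ vanishes for $s\ge t-\ell(t)+\ell_0$. So for any fixed $\ell_1$ and large $t$,

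$$\int_{\ell_0}^tR(t,s)d(s)\,ds\le\sqrt{\ell_0}\,\|z\|\,\bigl\|R(t,\cdot)\mathbf 1_{[0,t-\ell_1]}\bigr\|_2 .$$

The schedule is bounded, so Lemma 4.1 for the state $P_{t-\ell_1}S_t$ makes the last norm small. Let $t\to\infty$, then $\ell_1\to\infty$, then $\ell_0\to\infty$. ∎

*Proof of Theorem 3.* Part (b) is (3.5). Part (c) follows from Lemma 3.1(b), Lemma 4.2 and Proposition 4.3.

For (a), fix $s_0$ and $w<q$. Let $x=x(t)$ and $k(s)=\langle x_w,S_s\rangle$ for $s\le s_0$. For $v\le w$, monotonicity gives

$$0\le\mathbb E[B_v\eta(s)]=\langle x_v,S_s\rangle\le k(s).$$

The variable $M_w$ is a centered function of $B|_{[0,w]}$, and by (B1) it is Lipschitz for the supremum norm.

Condition on the rings $s_1<\dots<s_n\le s$, and average $S_s$ over the other marks. The result is a function of $(\eta(s_i))_{i\le n}$ with derivatives at most $C^n$. Gaussian interpolation bounds its covariance with $M_w$ by $C^{n+1}\sum_ik(s_i)$. Averaging over the clock and using Lemma 3.1(a), we obtain

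$$k(s)\le o(1)+C'\int_0^sk(s')\,ds',\qquad s\le s_0 .$$

Hence $k(s_0)\to0$ as $t\to\infty$. For large $t$,

$$0\le C(t,s_0)=\langle x,S_{s_0}\rangle\le k(s_0)+\sqrt{q-w}+o(1).$$

Let $w\uparrow q$. ∎

## 5 Counting the states visited: Theorems 1 and 2

Suppose that one of the two theorems fails. For Theorem 1 take $\beta=\infty$ and $\ell(t)=0$. For Theorem 2 take $\ell(t)=t^a/2$ for $t\ge1$. In both cases the dynamics equilibrates, and (3.2) gives $\alpha>0$ such that

$$g(x(t))\le t^{-\alpha}\qquad\text{for all large }t .\tag{5.1}$$

We derive a contradiction.

**Lemma 5.1 (Nearby times occupy the same state).** *In the setting of Theorem 2,*

$$\inf_{t-\ell(t)\le s\le t}p(t,s)\longrightarrow q .$$

*Proof.* Fix $\ell_0\ge1$, let $x'=P_{t-t^a}S_t$, and let $s\in[t-\ell(t),t-\ell_0]$. Write $\approx$ for equality up to $O(\ell_0^{-a/2})+o(1)$.

As in (4.2), the variables $P_sS_t$, $x'$ and $x(t)$ agree up to this error. So do $P_{s-\ell_0}S_s$ and $x(s)$. For large $t$, the state $x'$ is $\mathcal C_{s-\ell_0}$-measurable. Using (3.2),

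$$q\approx C(t,s)=\langle P_sS_t,S_s\rangle\approx\langle x',S_s\rangle=\langle x',P_{s-\ell_0}S_s\rangle\approx p(t,s).$$

Thus $\|x(t)-x(s)\|$ is small. For $s\in[t-\ell_0,t]$, compare both $x(t)$ and $x(s)$ with $x(t-2\ell_0)$. Finally let $\ell_0\to\infty$. ∎

*Proof of Theorems 1 and 2.*

*Step 1: parameters.* Put $\theta=\alpha/12$, and choose $k$ with

$$\tfrac\theta2\bigl(1+\tfrac\theta2\bigr)^{k-1}>1 .\tag{5.2}$$

Let $\kappa=q/(10k+10)$ and $w_j=10j\kappa$ for $1\le j\le k$. Constants below may depend on $k$.

Choose $t_1$ so large that the following hold for states at times at least $t_1$:

- (5.1) holds, and Proposition 3.2 applies with the parameters $\kappa^2$ and $q-5\kappa$;
- the errors in Corollary 3.3 are less than $\kappa/4$;
- for $t_1\le s\le t$,

$$p(t,s)\le q-5\kappa\quad\Longrightarrow\quad t-s\ge\max\{\kappa,\ell(t)\}.\tag{5.3}$$

For $\beta<\infty$, (5.3) is Lemma 5.1. For $\beta=\infty$ it follows from $C(t,s)\ge1-2(t-s)$.

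By Proposition 4.3, Lemma 4.1 and $\gamma>0$, there is $c_0>0$ with the following property. For every $L$, all sufficiently large $L$-light times $t$ satisfy

$$R\bigl(t,\{s\ge t_1:\ |p(t,s)-w_j|\le\kappa\}\bigr)\ge2c_0,\qquad1\le j\le k .$$

Take $L_0$ from Lemma 4.2, and put $L_j=2L_{j-1}/c_0$. A *$j$-predecessor* of $t$ is an $L_j$-light time $s\in[t_1,t]$ with $|p(t,s)-w_j|\le\kappa$. By Lemma 4.2 there is $t_2$ such that every $L_{j-1}$-light time $t\ge t_2$ satisfies

$$R\bigl(t,\{j\text{-predecessors of }t\}\bigr)\ge c_0 .\tag{5.4}$$

A *$j$-family* is a set of $L_j$-light times, all at least $t_1$, whose pairwise overlaps $p$ are at most $w_j+5\kappa$. By (5.3), its elements are at distance at least $\kappa$ from each other.

*Step 2: one cluster carries little response.* Let $s$ be a $j$-predecessor of $t$. We claim that

$$R\bigl(t,\{s'\ge t_1:\ p(s,s')>w_j+5\kappa\}\bigr)\le Cs^{-\theta}.\tag{5.5}$$

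Let $y=x(s)$ and $z=y_{w_j+4\kappa}-y_{w_j+3\kappa}$, and let $b'$ be the parameter of the ancestor $y_{w_j+3\kappa}$. By monotonicity,

$$\langle P_{b'}y,\ y-x(t)\rangle\ge w_j+3\kappa-p(t,s)\ge2\kappa .$$

Hence $\|P_{b'}(x(t)-y)\|\ge2\kappa$. Both states have gap at most $s^{-\alpha}$, so Proposition 3.2 gives $\mathbb E[x(t)\,Tz]\le Cs^{-\theta}$.

The variable $Tz$ is $\mathcal C_s$-measurable, and $s\le t-\ell(t)$ by (5.3). So (2.1) yields

$$\int_0^tR(t,s')\langle z,S_{s'}\rangle\,ds'=\mathbb E[x(t)\,Tz]\le Cs^{-\theta}.$$

By (2.3), $\langle z,S_{s'}\rangle\ge\langle z,x(s')\rangle\ge0$ for every $s'$. By (3.4), $\langle z,x(s')\rangle\ge\kappa/2$ on the set in (5.5). This proves the claim.

Now let $A\subset[s_*,\infty)$ be a set of $j$-predecessors of $t$. Take a maximal $j$-family inside $A$. The sets in (5.5) attached to its elements cover $A$. Hence

$$A\text{ contains a }j\text{-family of size at least }R(t,A)\,s_*^\theta/C .\tag{5.6}$$

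*Step 3: the first family.* Fix $i_0\ge3$. Choose an $L_0$-light time $t\ge t_2$ so large that $R(t,[0,2^{i_0}])\le c_0/2$.

By (5.4), for some $i\ge i_0$ the $1$-predecessors of $t$ in $[2^i,2^{i+1}]$ carry response at least $c_0/i^2$. If $i_0$ is large, (5.6) gives a $1$-family in $[0,2^{i+1}]$ of size $n_1\ge2^{i\theta/2}$.

*Step 4: growth.* Let $2\le j\le k$, and suppose that $[0,2^{i+1}]$ contains a $(j-1)$-family of large size $n$.

Let $s,s'$ be $j$-predecessors of distinct members $t,t'$ of this family. Then $p(s,s')\le w_j-4\kappa$. Indeed, otherwise two applications of (3.5) would give

$$p(t,t')>w_j-5\kappa=w_{j-1}+5\kappa .$$

In particular $|s-s'|\ge\kappa$. So at most $n/4+1$ members have a $j$-predecessor below $\kappa n/4$. At most $t_2/\kappa+1$ members lie below $t_2$. Discarding both kinds leaves at least $n/2$ members.

By (5.4) and (5.6), the $j$-predecessors of each remaining member contain a $j$-family of size at least $cn^\theta$. The union of these families is again a $j$-family, by the bound on $p(s,s')$ above. It lies in $[0,2^{i+1}]$ and has at least $n^{1+\theta/2}$ elements.

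*Step 5: conclusion.* After $k-1$ repetitions, $[0,2^{i+1}]$ contains a $k$-family with at least

$$2^{\,i\frac\theta2(1+\frac\theta2)^{k-1}}$$

elements. Its elements are at distance at least $\kappa$ from each other, so there are at most $2^{i+1}/\kappa+1$ of them. For large $i_0$ this contradicts (5.2). ∎

## 6 Open problems

- *Equilibration.* Does the quench at a fixed $\beta>1$ equilibrate at all? Our proof does not use detailed balance, and a negative answer would probably have to use it.
- *The true rate.* If equilibration occurs, is it at best logarithmic? A uniform bound on the total response would remove the growth of the constants $L_j$, which is the main loss in Section 5.
- *Tuned schedules.* Can a schedule chosen for the horizon $t$ reach $e_*-t^{-a}$? Its response may be carried by states that are far from optimal, to which Section 3 does not apply.
- *Relative entropy.* Does Theorem 2 hold for the relative entropy per spin with respect to the Gibbs measure, in place of $\Delta$?

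## Appendix A. The mean-field limit

Fix a finite time horizon. Constants may depend on it and on the schedule. The objects below are consistent as the horizon grows.

### A.1 Clones and a Volterra estimate

Consider a trunk, labelled $0$, and finitely many clones. Clone $k$ agrees with the trunk up to time $b_k\ge0$. Afterwards it uses the same clocks and fresh uniform variables. Indices are pairs $\tau=(k,t)$, where $(k,t)$ is identified with $(0,t)$ for $t\le b_k$.

*Data* consist of a positive semidefinite kernel $K(\tau,\tau')$ with unit diagonal and a function $\rho(\tau,s)$ with $\rho(\tau,0)=0$. Both are required to be Lipschitz in the time variables. Given data, let $\eta$ be Gaussian with covariance $K$, and run a cloned spin in the field

$$h(k,t)=\eta(k,t)+\int_0^tS(k,s)\,\rho\bigl((k,t),ds\bigr).$$

Define new data by

$$K'(\tau,\tau')=\mathbb E[S(\tau)S(\tau')],\qquad\rho'((k,t),s)=\mathbb E[S(k,t)\Lambda(k,s\wedge t)].$$

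Their Lipschitz constants do not depend on the input, because $S$ and $\Lambda$ move only at rings, by bounded amounts.

For two inputs, let $d(t)$ be their uniform distance over indices with time at most $t$. Let $d'(t)$ be the same distance for the outputs. Then

$$d'(t)\le C\int_0^td(s)\,ds .\tag{A.1}$$

To see this, condition on the rings $s_1<\dots<s_n\le t$. If $n=0$, the outputs agree. Otherwise each output is a sum over at most $C^n$ spin histories. Each term is a Gaussian expectation of a function of the fields at the rings, whose first two derivatives are at most $C^n$.

The two covariances differ by at most $d(s_n)$. By summation by parts, the two means differ by at most $C(n+1)d(s_n)$. Gaussian interpolation bounds the difference of the outputs by $C^nd(s_n)$. Averaging over the clock gives (A.1).

It follows that there is a unique fixed point, and that Picard iteration converges to it. Without clones, call it $(C,\rho)$, and put $R(t,s)=\partial_s\rho(t,s)$.

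Differentiating the update probabilities gives, for a ring $s_i\le t$,

$$\frac{\partial}{\partial\eta(s_i)}\mathbb E[S_t\mid\eta,\text{clock}]=\mathbb E\bigl[S_t\,(\Lambda(s_i)-\Lambda(s_i-))\mid\eta,\text{clock}\bigr].\tag{A.2}$$

Suppose that the input $\rho(t,\cdot)$ is nondecreasing for every $t$. Then the spin is a nondecreasing function of $\eta$, of $S_0$, and of the negatives of the uniform variables. By (A.2), the output $\rho'(t,\cdot)$ is nondecreasing too. Starting the iteration from $\rho=0$ shows that $R\ge0$.

### A.2 Proof of Proposition 2.1

We reveal the marks along a parameter $b\ge-1$:

- the clock is revealed at $b=-1$;
- $S_0$ is revealed at an independent uniform point of $[-1,0]$;
- each uniform variable is revealed at the time of its ring.

Let $Q$ be a continuous kernel with $0\preceq Q\preceq C$ in the positive semidefinite order. Split $\eta$ into independent Gaussian parts with covariances $Q$ and $C-Q$. Run two copies of the effective spin that share the first part and the marks revealed by $b$, and are otherwise independent. Put

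$$\Psi_b(Q)(t,s)=\mathbb E[S^1_tS^2_s].$$

This is the Gram kernel of the conditional expectations of the spins given the shared variables. Hence $0\preceq\Psi_b(Q)\preceq C$, and $\Psi_b(Q)$ increases with $b$ and $Q$ in the positive semidefinite order.

It also increases entrywise. Indeed, given the clock, the spins are monotone functions of the remaining variables. Raising the entries of the cross-covariance $Q$ raises $\mathbb E[S_t^1S_s^2]$ by Gaussian interpolation. Sharing more marks raises it by Harris's inequality.

The map $\Psi_b$ satisfies (A.1), by the same proof, and it is Lipschitz in $b$. Iteration from $Q=0$ therefore converges to a unique fixed point $Q_b$. This fixed point is continuous in $b$ and nondecreasing in both orders. Sign symmetry gives $Q_{-1}=0$. For $b\ge0$, uniqueness on $[0,b]^2$ gives $Q_b=C$ there.

Let $\eta_b(t)$ be a centered Gaussian family, independent of the marks, with

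$$\mathbb E[\eta_b(t)\eta_{b'}(s)]=Q_{b\wedge b'}(t,s).$$

Set $\eta(t)=\eta_t(t)$, which equals $\eta_b(t)$ for all $b\ge t$. Let $\mathcal C_b$ be generated by $(\eta_{b'})_{b'\le b}$ and the marks revealed by $b$. The fixed-point equation says that

$$\langle P_bS_t,P_{b'}S_s\rangle=Q_{b\wedge b'}(t,s).$$

So $T(P_bS_t)=\eta_b(t)$ defines an isometry. This proves (a) and (b).

Part (c) is Gaussian integration by parts together with (A.2). For (d), the jump of $\Lambda$ at a ring $s$ has conditional mean zero and conditional variance at most $\beta(s)^2$, given the past and the whole Gaussian family. The identity in (2.2) is the definition of $R$. ∎

### A.3 Proof of Proposition 2.2

Clone the $N$-spin dynamics as in A.1, and define $\Lambda_j$ at each site $j$. Set

$$K_N(\tau,\tau')=\frac{\sigma(\tau)\cdot\sigma(\tau')}N,\qquad\rho_N((k,t),s)=\frac1N\sum_j\sigma_j(k,t)\Lambda_j(k,s\wedge t).$$

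By the law of large numbers for the clocks, these are tight in the uniform norm, and their limit points are Lipschitz data. We show that every limit point is the fixed point of A.1.

*A reference law.* Write $S$ for the spin at site $N$, and $g_j=G_{Nj}$ for $j<N$. Under a reference law $\mathbb P^0$, let the other sites ignore site $N$, and let $S$ take independent uniform values at its rings. Then $g$ is independent of all trajectories. The true law has density

$$\mathcal L=\prod_{\text{updates of }N}\bigl(1+S\tanh(\beta(t)\,g\cdot\sigma)\bigr)\ \prod_{j<N}\exp\Bigl(g_jA_j-\tfrac12g_j^2D_j+O(n_j|g_j|^3)\Bigr).$$

Here $n_j$ counts the updates of site $j$. With $h_j^-$ the field at $j$ without site $N$,

$$A_j=\sum_{\text{updates of }j}\beta(t)\,S\,\bigl(\sigma_j-\tanh\beta(t)h_j^-\bigr),\qquad D_j=\sum_{\text{updates of }j}\beta(t)^2\operatorname{sech}^2\bigl(\beta(t)h_j^-\bigr).$$

Condition on the clocks and on $S$. Then $\sum_j(A_j^2-D_j)$ is the final value of a martingale, with variance $O(\sum_jn_j^3)$. Also $\sum_j(g_j^2-1/N)D_j\to0$ in probability. So the second product equals

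$$\exp\Bigl(g\cdot A-\frac{|A|^2}{2N}+o_{\mathbb P^0}(1)\Bigr).\tag{A.3}$$

The relative entropy of the true law with respect to $\mathbb P^0$ is at most $C\,\mathbb E[n_N+\sum_jn_jg_j^2]\le C$. So $\mathcal L$ is uniformly integrable. The density obtained by dropping the error in (A.3) is uniformly integrable on $\{\sum_jn_j^2\le CN\}$, an event of probability tending to one. Hence we may drop the error in expectations of bounded observables.

*The shift.* Multiplication by $\exp(g\cdot A-|A|^2/2N)$ translates $g$ by $A/N$. For $\tau=(k,t)$, the field $g\cdot\sigma(\tau)$ thus acquires the mean

$$\frac{A\cdot\sigma(\tau)}N=\int_0^tS(k,s)\,\rho_N(\tau,ds)+o(1).$$

To check this, execute first the updates that lead to $\tau$. They give the integral. The remaining updates contribute a martingale of variance $O(1/N)$. Omitting site $N$ and replacing the fields by $h_j^-$ changes $(K_N,\rho_N)$ by $o(1)$, and makes this pair independent of $g$ under $\mathbb P^0$.

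The centered part of the field has covariance $K_N+o(1)$. The first product in $\mathcal L$ restores the update probabilities at site $N$.

*Identification.* Pass to a subsequence along which $(K_N,\rho_N)$ converges in law. Conditionally on its limit $(K,\rho)$, the spin and field at site $N$ converge to the cloned process with data $(K,\rho)$. The sites are exchangeable, so the conditional expectations that define $(K',\rho')$ equal $(K,\rho)$. By (A.1), the limit is the unique fixed point, and it is deterministic.

This fixed point is realized in A.2 by resampling, for clone $k$, everything revealed after $b_k$.

*The stated limits.* Given the disorder, the clocks and the trunk, clones that branch at $t-\ell$ are independent with mean $m(t,\ell)$ at time $t$. Two clones give the limit of $m\cdot m'/N$, and $n$ clones give the $n$-th moment of $m_1$.

For the energy, take two clones. The fields are bounded in $L^2$, because $\mathbb E\|G\|_{\rm op}^2\le C$ and the sites are exchangeable. Hence

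$$\frac{\mathbb EH_N(m)}N\longrightarrow\frac12\mathbb E[x\,h(t)]=\frac12\mathbb E[x\,Tx]+\frac12\int_0^tR(t,s)\langle x,S_s\rangle\,ds=\mathbb E[x\,Tx].$$

The last equality is (2.1).

Finally, the derivative in the last assertion of the proposition is $\mathbb E\rho_N(t,s)$, which tends to $\rho(t,s)$. ∎

## Appendix B. The Parisi equation

**(B1) Regularity.** The function $\Phi$ is continuous on $[0,1]\times\mathbb R$. It is even, convex and $1$-Lipschitz in $y$. For $\bar q<1$, its spatial derivatives of every positive order are bounded and continuous on $[0,\bar q]\times\mathbb R$. Itô's formula applies to $\Phi$ and to these derivatives. See [JT16] for $\beta<\infty$ and [CHL18] for $\beta=\infty$. The formula for $\Phi$ itself extends to $w=1$ by continuity, since $\gamma$ is integrable.

**(B2) $\gamma$ is positive somewhere in $(0,q)$.** For $\beta<\infty$, the origin belongs to the support of the Parisi measure [AC15, Theorem 1]. For $\beta=\infty$, $\gamma$ takes infinitely many values [ACZ20].

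**(B3) Positivity and decay.** On $[0,\bar q]\times\mathbb R$ we have $\Phi_{yy}>0$, and $\Phi_{yy}\to0$ uniformly as $|y|\to\infty$.

Start the Auffinger–Chen process at $(w,y)$. Then $\Phi_{yy}(w,y)\ge\mathbb E\,\Phi_{yy}(w',X^*_{w'})$ for $w<w'<1$. The right side is positive, because $X^*_{w'}$ has full support and $\Phi(w',\cdot)$ is not affine.

The drift of $X^*$ integrates to at most $\int_0^1\gamma$, and $\Phi_y(w,y)=\mathbb E\,\Phi_y(1,X^*_1)$. So $\Phi_y\to\pm1$ uniformly as $y\to\pm\infty$. Since $\Phi_{yyy}$ is bounded, $\Phi_{yy}\to0$.

**(B4) Bounds near the endpoint.** We have $|\Phi_{yy}(w,\cdot)|\le C(1-w)^{-1}$ and $|\Phi_{yyy}(w,\cdot)|\le C(1-w)^{-2}$.

Let $d=(1-w)/2$ and $f(s,y)=\Phi_y(w+d^2s,\,d\cdot y)$ for $s\in[0,1]$. Then $|f|\le1$, and

$$f_s+\tfrac12f_{yy}+c(s)ff_y=0,\qquad c(s)=d\,\gamma(w+d^2s).$$

Since $\gamma$ is nondecreasing, $0\le c\le\int_0^1\gamma$. Duhamel's formula and the smoothing bound for the heat kernel give $|f_y|\le C(1-s)^{-1/2}$. The same argument for $f_y$ on $[0,\frac12]$ bounds $f_{yy}(0,\cdot)$. Scaling back gives the claim.
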